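\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Spectral gap conditions]{Spectral gap conditions for random
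walks on products of compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact, connected, semisimple Lie group with $n$ simple
factors, and let $\mu$ be a Borel probability measure on $G$. It
induces measures $\mu_1,\dots,\mu_n$ on the adjoint simple factors. We
prove that $\mu$ has a spectral gap exactly when each $\mu_i$ has one
and $\mu$ is {\em separated}, a condition that involves only the
adjoint representations of pairs of factors. We also determine the
gap up to a factor $O(n)$. This solves the spectral gap disjointness
problem of Dodds and Furman for connected Lie groups. The same method
shows that, on a simple factor, the gap of an adapted measure can be
tested on any one non-trivial homogeneous space. No arithmetic
hypothesis is made.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact, connected, semisimple Lie group and let $\mu$ be
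a Borel probability measure on $G$. For a unitary or orthogonal
representation $V$ of $G$ and $v\in V$, put
\begin{equation}\label{eq.energy}
  \cE(v) := \frac12\int_G \|gv-v\|^2\,d\mu(g),\qquad
  \gamma(\mu;V) := \inf_{\|v\|=1}\cE(v).
\end{equation}
Let $\gamma(\mu)$ be the infimum of $\gamma(\mu;V)$ over the
non-trivial irreducible $V$. One says that $\mu$ has a {\em spectral
gap} if $\gamma(\mu)>0$. Equivalently, if
$T_\mu f(x):=\int f(g^{-1}x)\,d\mu(g)$, then $1-T_\mu$ is invertible
on the space $L^2_0(G)$ of functions with mean zero. A spectral gap
passes to every quotient of $G$. Here we go in the opposite direction
and recover the gap of $\mu$ from the gaps on the simple quotients.

The statement requires a little notation. Write the Lie algebra of $G$
as a sum $\fg_1\oplus\dots\oplus\fg_n$ of simple ideals, each with the
inner product given by minus its Killing form. Let $\Ad_i$ be the
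action of $G$ on $\fg_i$. Then $G_i:=\Ad_i(G)$ is an adjoint simple
group, and we denote by $\mu_i$ the image of $\mu$ in $G_i$. For
$i\ne j$, let
\begin{equation}\label{eq.sigmaij}
  \sigma_{ij}(\mu) := \min_\theta \int_G
  \|\theta\Ad_i(g)-\Ad_j(g)\theta\|_{\HS}^2\,d\mu(g),
\end{equation}
where $\theta$ runs over the Lie algebra isomorphisms
$\fg_i\to\fg_j$. If there are none, we let $\sigma_{ij}(\mu)=\infty$.

\begin{definition}
We call $\mu$ {\em separated} if $\sigma_{ij}(\mu)>0$ for all
$i\neq j$, that is, if no image of $\mu$ in a product $G_i\times G_j$
is carried by the graph of an isomorphism. We set
\[
  m(\mu) := \min\big\{\,\gamma(\mu_i),\ \sigma_{jk}(\mu)\ \big|\
  1\le i,j,k\le n,\ j\ne k\,\big\}.
\]
\end{definition}

\begin{theorem}\label{thm.main}
There is $c>0$, depending only on $\max_i\dim\fg_i$, such that every
Borel probability measure $\mu$ on $G$ satisfies
\[
  \frac cn\, m(\mu)\ \le\ \gamma(\mu)\ \le\ m(\mu).
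\]
In particular, $\mu$ has a spectral gap if and only if it is separated
and each $\mu_i$ has a spectral gap.
\end{theorem}

For a map $\tau$ from a finite set $\cA$ to a compact group $K$, let
$\kappa_\tau$ be one minus the norm on $L^2_0(K)$ of the average of
the translations by the elements $\tau(a)$. The {\em spectral gap
disjointness problem} of Dodds and Furman \cite[Section 8]{DF} asks
when maps $\tau_1,\dots,\tau_n$ with spectral gaps combine into a map
to $K^n$ with a spectral gap, and asks for a lower bound in terms of
$n$ and the numbers $\kappa_{\tau_i}$. If $K$ is a connected Lie
group, then $\kappa_\tau>0$ forces $K$ to be semisimple, so Theorem
\ref{thm.main} applies to $K^n$. For simple $K$ the answer reads as
follows.

\begin{corollary}\label{cor.DF}
Let $K$ be a compact, connected Lie group with simple Lie algebra
$\mathfrak k$, let $\tau=(\tau_1,\dots,\tau_n):\cA\to K^n$, and put
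\[
  s_{ij} := \min_{\theta\in\Aut(\mathfrak k)}\frac1{|\cA|^2}
  \sum_{a,b\in\cA}\big\|\theta\Ad\big(\tau_i(a)^{-1}\tau_i(b)\big)
  -\Ad\big(\tau_j(a)^{-1}\tau_j(b)\big)\theta\big\|_{\HS}^2 .
\]
If $m$ is the least of the numbers $\kappa_{\tau_i}$ and $s_{ij}$,
$i\ne j$, then $c\,m/n\le\kappa_\tau\le m$, where $c>0$ depends only
on $K$.
\end{corollary}

The upper bound shows that the numbers $s_{ij}$ cannot be left out.

Our second result concerns a single factor. Let $\pi_\lambda$ be the
irreducible representation with highest weight $\lambda$. Fix a
bi-invariant Riemannian distance $d$ on $G$, of diameter at most $1$,
and let
\begin{equation}\label{eq.sigma}
  \sigma(\mu) := \inf_H\int_G d(g,H)^2\,d\mu(g),
\end{equation}
where $H$ runs over the proper closed subgroups. This number is
positive if $\mu$ is {\em adapted}, meaning that its support generates
a dense subgroup (Lemma \ref{lem.fixed}).

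\begin{definition}
A set $\Lambda$ of non-zero highest weights is {\em thick} if the
positive integers of the form $\lfloor\log_2|\lambda|\rfloor$,
$\lambda\in\Lambda$, have positive lower density.
\end{definition}

\begin{theorem}\label{thm.thick}
Let $G$ be simple and adjoint, and let $\Lambda$ be thick. There is
$c=c(G,\Lambda)>0$ such that, for every $\mu$,
\[
  \gamma(\mu)\ \ge\ c\,\min\Big\{\sigma(\mu),\
  \inf_{\lambda\in\Lambda}\gamma(\mu;\pi_\lambda)\Big\}.
\]
\end{theorem}

\begin{corollary}\label{cor.fredholm}
Let $\mu$ be adapted.
\begin{enumerate}[(i)]
\item Let $G$ be simple and adjoint, let $H$ be a proper closed
subgroup, and let $L^2(G)_\alpha$, $\alpha\in\widehat H$, be an
isotypical component for the right action of $H$. Then $1-T_\mu$ is
Fredholm on $L^2(G)_\alpha$ if and only if $\mu$ has a spectral gap.
\item Let $G=\SO(k)$, with $k\ge3$ and $k\ne4$. Then $\mu$ has a
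spectral gap if and only if $\gamma(\mu;L^2_0(S^{k-1}))>0$.
\end{enumerate}
\end{corollary}

The closest earlier result is due to Golsefidy, Mallahi-Karai and
Mohammadi \cite{GMM}. They deduce a gap from the gaps of the marginals
for a product of two groups that are not locally isomorphic, and they
also treat $p$-adic groups, which we do not. In the real case, Theorem
\ref{thm.main} allows isomorphic factors and any number of factors,
and its bound is linear. Dodds and Furman treat a special construction
in $\SO(3)^n$ \cite[Theorem 8.1]{DF}. For
$\operatorname{SL}_2(\mathbb F_p)\times\operatorname{SL}_2(\mathbb F_p)$,
the corresponding question of Lindenstrauss and Varj\'u was answered
in \cite{GS}. Adapted measures supported on matrices with algebraic
entries have a gap by \cite{BG,BdS,HdS}. Conjecturally all adapted
measures do. That conjecture, which would imply our qualitative
statements, is not settled here. We also do not know whether the
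factor $1/n$ is necessary.

The proof uses the method of Bourgain and Gamburd \cite{BG}, in the
form given in \cite{BdS}, with the product theorem of \cite{HdS}. The
method requires that the random walk not concentrate near a proper
subgroup, and this is where arithmetic usually enters. We show instead
that such a concentration produces an almost invariant function with
very small support on a sphere, then on a space of frames, and finally
on a simple factor. Shrinking stabilizers by taking powers of an
action is a standard device; for non-concentration on subgroups of
discrete linear groups, see \cite{BB}. The passage from two factors to
$n$ factors is a spectral form of the classical fact that a subgroup
of a product of perfect groups which maps onto all pairs of factors is
the whole product. See \cite{GV} for a form of this fact for mixing in
finite groups.

\section{Background material}\label{sec.background}

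We collect here the facts on subgroups, convolutions and characters
that will be needed. The notation $a\ll b$ means $a\le Cb$ with $C$
depending only on $G$. Haar measures have mass one and $q:=\dim G$. We
write $B(r)$ for the closed ball of radius $r$ about the identity,
$A^{(r)}$ for the closed $r$-neighborhood of a set $A$, and $\cN(A,r)$
for the least number of $r$-balls that cover $A$. The weights of
$\pi_\lambda$ have norm at most $|\lambda|$. This and the Weyl
dimension formula give
\begin{equation}\label{eq.weyl}
  \|\pi_\lambda(g)-1\|\ll|\lambda|\,d(g,1),\qquad
  d_\lambda:=\dim\pi_\lambda\gg|\lambda|.
\end{equation}

The quantities \eqref{eq.energy}, \eqref{eq.sigmaij} and
\eqref{eq.sigma} do not change if $\mu$ is averaged with its image
$\check\mu$ under inversion. In proving the two theorems we therefore
assume that $\mu$ is symmetric. In any representation $\pi$, the
operator $\Delta:=1-\pi(\mu)$ is then non-negative, and
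$\cE(v)=\langle\Delta v,v\rangle$. The probability measures
\[
  h_t := e^{-t}\sum_{k\ge0}\frac{t^k}{k!}\,\mu^{*k},\qquad t\ge0,
\]
satisfy $h_s*h_t=h_{s+t}$ and $\pi(h_t)=e^{-t\Delta}$.

\begin{lemma}\label{lem.fixed}
There is a finite set $\cV$ of non-trivial irreducible real orthogonal
representations of $G$ such that each proper closed subgroup fixes a
unit vector in some $V\in\cV$. Consequently,
$\gamma(\mu)\ll\sigma(\mu)$, and $\sigma(\mu)>0$ if $\mu$ is adapted.
\end{lemma}

\begin{proof}
List the non-trivial irreducible real representations as
$V_1,V_2,\dots$. If the first claim fails, there are proper closed
subgroups $H_k$ with no fixed unit vector in $V_1,\dots,V_k$. By the
Peter--Weyl theorem, their Haar measures converge weakly to that of
$G$. Each non-empty open set therefore meets $H_k$ for large $k$. This
is impossible, because the pairs that generate a dense subgroup form a
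non-empty open subset of $G\times G$ \cite{Field}.

If $H$ fixes the unit vector $v\in V\in\cV$, then
$\|gv-v\|\ll d(g,H)$. Hence
$\gamma(\mu)\le\min_{V\in\cV}\gamma(\mu;V)\ll\sigma(\mu)$. For adapted
$\mu$ the middle term is positive, by compactness of the unit spheres.
\end{proof}

We shall use the following two theorems.

\smallskip\noindent
{\em The product theorem} \cite[Theorem 1.2]{HdS}. There is a
neighborhood $U$ of $1$ in $G$ such that, for each $\kappa>0$, there
is $\varepsilon_1\in(0,1)$ with the following property for all small
$\delta$. Suppose that $A\subset U$ and that
\begin{enumerate}[(a)]
\item $\cN(A,\delta)\le\delta^{-q+\kappa}$;
\item for each proper closed connected normal subgroup $G'$ and each
$\rho\ge\delta$, at least $\delta^{\varepsilon_1}\rho^{-\kappa}$ balls
of radius $\rho$ are needed to cover the image of $A$ in $G/G'$;
\item $A\not\subset H^{(\delta^{\varepsilon_1})}$ for each proper
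closed connected subgroup $H$.
\end{enumerate}
Then $\cN(AAA,\delta)\ge\delta^{-\varepsilon_1}\cN(A,\delta)$.

\smallskip\noindent
{\em The Balog--Szemer\'edi--Gowers theorem} \cite[Theorem 6.10]{Tao}.
Let $R\ge2$, let $A,B\subset G$ be non-empty, and put
$M=(\cN(A,\delta)\cN(B,\delta))^{1/2}$. Suppose that the set of
$(a,b,a',b')\in(A\times B)^2$ with $d(ab,a'b')\le\delta$ has
$\delta$-covering number at least $M^3/R$. Then there are $x\in G$ and
a symmetric set $D$ such that $DD$ is covered by $R^{O(1)}$ left
translates of $D$, and
\[
  \cN(D,\delta)\le R^{O(1)}M,\qquad
  \cN(A\cap xD,\delta)\ge R^{-O(1)}\cN(A,\delta).
\]

Let $P_\delta$ be the probability density proportional to
$\one_{B(\delta)}$, and put $\nu_\delta:=\nu*P_\delta$ for a measure
$\nu$. For simple groups, the next lemma is essentially
\cite[Lemma 2.5]{BdS}. We repeat that argument in order to cover
semisimple groups.

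\begin{lemma}\label{lem.flat}
For each $\kappa\in(0,1/4]$ there is $\varepsilon_0\in(0,1)$ such that
the following holds for all small $\delta$. Let $\nu$ be a probability
measure with $\|\nu_\delta\|_2\ge\delta^{-1/4}$ and
\begin{equation}\label{eq.nonconc}
  \nu(xH^{(\rho)})\le\delta^{-\varepsilon_0}\rho^\kappa
\end{equation}
for all $x\in G$, all $\rho\ge\delta$, and all proper closed subgroups
$H$. Then
$\|(\nu*\nu)_\delta\|_2\le\delta^{\varepsilon_0}\|\nu_\delta\|_2$.
\end{lemma}

\begin{proof}
Write $a\lesssim b$ for $a\le\delta^{-O(\varepsilon_0)}b$, and
$a\approx b$ for $a\lesssim b\lesssim a$. Suppose that the conclusion
fails. Since $P_\delta$ is central and $P_\delta\ll P_\delta*P_\delta$,
we have $\|\nu_\delta*\nu_\delta\|_2\gg
\delta^{\varepsilon_0}\|\nu_\delta\|_2$.

Take a maximal $\delta$-separated set $X$ and a Borel partition of $G$
into cells $Q_x\subset xB(\delta)$, $x\in X$. Let $X_j$ consist of the
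$x$ with $2^{-j-1}<\nu(Q_x)\le2^{-j}$, and let $\nu^j$ be the
restriction of $\nu$ to the corresponding cells. The cells of mass at
most $\delta^{2q}$ have total mass $O(\delta^q)$ and can be
discarded. Only $O(\log(1/\delta))$ indices remain, so
$\|\nu^j_\delta*\nu^k_\delta\|_2\gtrsim\|\nu_\delta\|_2$ for some
$j,k$. By Young's inequality, $\nu^j_\delta$ and $\nu^k_\delta$ both
have $L^1$-norm $\approx1$ and $L^2$-norm $\approx\|\nu_\delta\|_2$.
It follows that
\[
  2^j\approx2^k\approx|X_j|\approx|X_k|\approx
  M:=\delta^{-q}\|\nu_\delta\|_2^{-2}\le\delta^{-q+1/2}.
\]
With $A_j:=X_j^{(2\delta)}$, we have
$\nu_\delta^j\ll2^{-j}\delta^{-q}\one_{A_j}$, and hence
$\|\one_{A_j}*\one_{A_k}\|_2^2\gtrsim M^3\delta^{3q}$. The left side
is the measure of the set of triples $(a,b,a')$ that extend to a
solution of $ab=a'b'$ in $(A_j\times A_k)^2$. The
Balog--Szemer\'edi--Gowers theorem thus applies with $R\lesssim1$. For
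the resulting $D$ and $x$, the symmetric set $A:=D^{(3\delta)}$
satisfies
\[
  \nu(xA)\gtrsim1,\qquad \cN(A^6,\delta)\lesssim\cN(A,\delta)\lesssim M .
\]

Let $A':=A^2\cap U$. Cover $G$ by $O(1)$ balls $B$ with
$B^{-1}B\subset U$. If $y\in xA\cap B$, then $xA\cap B\subset yA'$.
Therefore $\cN(A',\delta)\gg\cN(A,\delta)$, and $\nu(yA')\gtrsim1$ for
some $y$. Choose $\varepsilon_0$ small in terms of $\kappa$ and
$\varepsilon_1$. Then $A'$ satisfies (a) by the bound on $M$. It
satisfies (b) and (c) by \eqref{eq.nonconc}, since
$\nu(yA')\gtrsim1$. But $\cN(A'A'A',\delta)\lesssim\cN(A',\delta)$,
which contradicts the product theorem.
\end{proof}

The last lemma of this section is needed only for Theorem
\ref{thm.thick}. Let $\chi_\lambda$ be the character of $\pi_\lambda$.

\begin{lemma}\label{lem.char}
If $G$ is simple and adjoint, there is $a>0$ such that
\[
  |\chi_\lambda(g)|\ll d_\lambda\,\big(|\lambda|\,d(g,1)\big)^{-a}
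  \qquad\text{for all }\lambda\ne0,\ g\ne1.
\]
\end{lemma}

\begin{proof}
Consider a family of real analytic functions $\varphi:G\to\mathbb R$
that is compact in the $C^\infty$ topology. If no member is constant,
then near each pair $(\varphi,x)$ some derivative of positive order
stays away from zero. Van der Corput's lemma
\cite[Chapter VIII, Proposition 5]{Stein} and compactness then give
$|\int e^{is\varphi}|\le Cs^{-a}$ for $s\ge1$, with $C,a>0$ depending
only on the family. If no member vanishes identically, the
corresponding sublevel set estimate \cite{CCW} shows in the same way
that $\{|\varphi|\le s\}$ has measure at most $Cs^a$.

Suppose first that $g=\exp X$ with $|X|=d(g,1)$ small. The formula of
Harish-Chandra and Kirillov \cite[Chapter 5]{Kirillov} reads
\[
  p(X)\,\chi_\lambda(\exp X)
  =d_\lambda\int_G e^{i\langle\lambda+\varrho,\Ad(x)X\rangle}\,dx .
\]
Here $\varrho$ is half the sum of the positive roots, and $p$ is a
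smooth function, independent of $\lambda$, with $p(0)=1$. For unit
vectors $\xi$ and $Y$, the function
$x\mapsto\langle\xi,\Ad(x)Y\rangle$ is not constant, because $\Ad$ is
irreducible and non-trivial. The first estimate gives the claim.

Now let $g$ range over a compact set that does not contain $1$. Write
$\lambda=\sum n_k\omega_k$ in terms of the fundamental weights, and
choose $k$ with $n_k\gg|\lambda|$. Denote unit highest weight vectors
by $v_\lambda$. The function
$\psi(x):=|\langle xv_{\omega_k},v_{\omega_k}\rangle|^2$ descends from
the universal cover to an analytic function on $G$. It is at most $1$,
with equality exactly on a proper closed subgroup. That subgroup
contains no non-trivial conjugacy class, so $1-\psi(x^{-1}gx)$ does
not vanish for all $x$. Since $v_\lambda$ is the tensor product of the
vectors $v_{\omega_l}^{\otimes n_l}$, Schur's lemma and the second
estimate give
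\[
  \frac{|\chi_\lambda(g)|}{d_\lambda}
  =\Big|\int_G\langle x^{-1}gx\,v_\lambda,v_\lambda\rangle\,dx\Big|
  \le\int_G\psi(x^{-1}gx)^{n_k/2}\,dx\ll n_k^{-a}.\qedhere
\]
\end{proof}

\section{Almost invariant functions and the proof of the main theorem}

For a non-empty set $S\subset\{1,\dots,n\}$, let $\mu_S$ be the image
of $\mu$ in $G_S:=\prod_{i\in S}G_i$, and put
$\gamma_k:=\min_{|S|\le k}\gamma(\mu_S)$. The dependence on $n$ is
dealt with first.

\begin{proposition}\label{prop.pairs}
We have $\gamma(\mu)\ge\gamma_2/(128\,n)$.
\end{proposition}

\begin{proof}
A non-trivial irreducible representation of $G$ has the form
$V_S=\bigotimes_{i\in S}V_i$, where $V_i$ is an irreducible
representation of the universal cover of $G_i$ and $\dim V_i\ge2$. Let
$|S|/2<t\le|S|$, and let $T\subset S$ consist of $t$ indices for which
$\dim V_i$ is largest. Then
\[
  \dim V_{S\smallsetminus T}/\dim V_T\le2^{|S|-2t}.
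\]
Regard a unit vector $A\in V_S$ as an operator
$V_{S\smallsetminus T}^*\to V_T$, and let $R(A):=(AA^*)^{1/2}$. This
is a unit vector of $\End(V_T)$ for the Hilbert--Schmidt norm, and the
map $R$ is equivariant. The inequality of Araki and Yamagami \cite{AY}
states that $\|R(A)-R(B)\|_{\HS}^2\le2\|A-B\|^2_{\HS}$. Hence
$\cE(R(A))\le2\cE(A)$.

The action on $\End(V_T)$ factors through $G_T$, and its invariant
vectors are the scalars. The scalar part of $R(A)$ has squared norm
$(\tr R(A))^2/\dim V_T$. This is at most
$\operatorname{rank}(A)/\dim V_T\le2^{|S|-2t}$. We obtain
\begin{equation}\label{eq.halving}
  \gamma(\mu;V_S)\ge\tfrac12\big(1-2^{|S|-2t}\big)\,\gamma(\mu_T).
\end{equation}

Taking $T=S$ gives $\gamma(\mu)\ge\gamma_n/4$. Applying
\eqref{eq.halving} to the representations of the groups $G_S$ gives
$\gamma_k\ge\frac12(1-2^{k-2t})\gamma_t$ whenever $t\le k<2t$. In
particular, $\gamma_3\ge\gamma_2/4$. The integers $k_l:=2^l+l+2$
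satisfy $k_0=3$ and $2k_l-k_{l+1}=l+1$, so
\[
  \gamma_{k_l}\ge2^{-l}\gamma_3\prod_{j\ge1}(1-2^{-j})
  \ge2^{-l}\gamma_2/16 .
\]
It remains to choose $l$ with $n\le2^l<2n$.
\end{proof}

We may now work with a fixed group. Until the end of Subsection
\ref{ssec.large}, $G$ is a product of adjoint simple groups $G_i$.
Both theorems will follow from the solution of the following problem.

\begin{problem}\label{problem}
Suppose that $\gamma(\mu)<\varepsilon$, with $\varepsilon$ much
smaller than $\sigma(\mu)$. Find a function $f\neq0$ on one of the
factors $G_i$ that has very small support and satisfies
$\cE(f)=O(\varepsilon)\|f\|_2^2$.
\end{problem}

\subsection{Calculation for bounded highest weights}

On a fixed representation, the gap is controlled by $\sigma(\mu)$.

\begin{lemma}\label{lem.low}
Let $V$ be a finite dimensional representation without non-zero
invariant vectors. There is $c_V>0$ such that
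$\gamma(\mu;V)\ge c_V\,\sigma(\mu)$ for all $\mu$.
\end{lemma}

\begin{proof}
Let $v_0$ be a unit vector. Its stabilizer $H$ is a proper closed
subgroup. On a small compact invariant tubular neighborhood of the
orbit $Gv_0$, the nearest point map onto $Gv_0$ is equivariant and
Lipschitz. Moreover, $G/H\to Gv_0$ is bi-Lipschitz. If $v$ lies in
this neighborhood and its nearest point is $xv_0$, then
\[
  \|gv-v\|\ge c\,d(gxH,xH)=c\,d(g,xHx^{-1})\qquad\text{for all }g\in G,
\]
with $c=c(v_0)>0$. Thus $\cE(v)\ge c^2\sigma(\mu)/2$. Finitely many
such neighborhoods cover the unit sphere.
\end{proof}

\begin{lemma}\label{lem.goursat}
If $n\le2$, then $\sigma(\mu)\gg m(\mu)$.
\end{lemma}

\begin{proof}
Let $H$ be a proper closed subgroup. If its image in some $G_i$ is
proper, then Lemma \ref{lem.fixed} gives
$\int d(g,H)^2\,d\mu\gg\sigma(\mu_i)\gg\gamma(\mu_i)$. Otherwise $n=2$
and, by Goursat's lemma, $H$ is the graph of a Lie group isomorphism
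$G_1\to G_2$. Its differential is an $H$-fixed vector of
$\Hom(\fg_1,\fg_2)$, and therefore
$\sigma_{12}(\mu)\ll\int d(g,H)^2\,d\mu$.
\end{proof}

\subsection{Calculation for large highest weights}\label{ssec.large}

\subsubsection{Concentration near a subgroup}

We run the argument of \cite{BG,BdS}, which ends with the multiplicity
bound of Sarnak and Xue \cite{SX}, and keep track of the time.

\begin{lemma}\label{lem.conc}
Let $\kappa\in(0,1/4]$ and $\rho_0>0$. There are $C_1,\lambda_0>0$
with the following property. If $\varepsilon>0$ and
$\gamma(\mu;\pi_\lambda)\le\varepsilon$ for some $\lambda$ with
$|\lambda|\ge\lambda_0$, then there are $\rho\in(0,\rho_0)$, $t>0$,
$x\in G$ and a proper closed subgroup $H$ such that
\begin{equation}\label{eq.conc}
  h_t(xH^{(\rho)})\ge\rho^\kappa
  \qquad\text{and}\qquad \log(1/\rho)\le C_1\varepsilon t .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq.weyl}, there is $c=c(G)>0$ such that, with
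$\delta:=c/|\lambda|$, we have $\|\pi_\lambda(P_\delta)-1\|\le1/2$.
Let $\varepsilon_0$ be given by Lemma \ref{lem.flat}, and set
\[
  J:=\lceil q/\varepsilon_0\rceil,\qquad C_1:=2^{J+3},\qquad
  t:=\frac{\log(1/\delta)}{C_1\varepsilon}.
\]
Suppose that $h_t$ satisfies \eqref{eq.nonconc}. Then so does
$h_s=h_{s-t}*h_t$ for every $s\ge t$. The norm $\|(h_s)_\delta\|_2$ is
non-increasing in $s$ and is $O(\delta^{-q/2})$. At most $J$
applications of Lemma \ref{lem.flat} thus give
$\|(h_s)_\delta\|_2\le\delta^{-1/4}$ for $s=2^Jt$. By the Plancherel
formula and \eqref{eq.weyl},
\[
  \delta^{-1/2}\ge d_\lambda\|\pi_\lambda(h_s)\pi_\lambda(P_\delta)\|^2
  \ge\tfrac14 d_\lambda\,e^{-2\varepsilon s}
  \gg\delta^{-1}\delta^{1/4}.
\]
This is false if $\lambda_0$ is large. Hence
$h_t(xH^{(\rho)})>\delta^{-\varepsilon_0}\rho^\kappa$ for some $x$,
$H$ and $\rho\ge\delta$, and \eqref{eq.conc} follows. Finally,
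$h_t$ has mass one, so $\rho<\delta^{\varepsilon_0/\kappa}$. This is
less than $\rho_0$ if $\lambda_0$ is large.
\end{proof}

\subsubsection{A function with small support on a sphere}

Let $S(V)$ be the unit sphere of $V$, with its invariant probability
measure. The truncation in the next proof is the one that relates the
Nash and Faber--Krahn inequalities; see \cite{BCLS}.

\begin{lemma}\label{lem.sphere}
Suppose that \eqref{eq.conc} holds with $\kappa\le1/4$ and with $\rho$
small in terms of $G$. Then there are $V\in\cV$, of dimension $N$ say,
and a continuous function $w\ge0$ on $S(V)$ such that
\begin{enumerate}[(i)]
\item $\|w\|_2=1$ and $\cE(w)\le C_1\varepsilon$;
\item $\{w>0\}$ is covered by $O(\rho^{-2\kappa N})$ balls of radius
$O(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem.fixed}, $H$ fixes a unit vector $v$ in some
$V\in\cV$. Choose $\ell=\ell(G)\ge1$ such that
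$\|gv-xv\|\le\ell\rho/4$ for $g\in xH^{(\rho)}$. On $S(V)$, define
\[
  \varphi(y):=\Big(1-\frac{\|y-v\|}{\ell\rho}\Big)_+,\qquad
  u(y):=(e^{-t\Delta}\varphi)(y)
  =\int_G\Big(1-\frac{\|y-gv\|}{\ell\rho}\Big)_+dh_t(g).
\]
The function $u$ takes values in $[0,1]$ and is
$(\ell\rho)^{-1}$-Lipschitz. By \eqref{eq.conc}, it is at least
$\rho^\kappa/2$ within distance $\ell\rho/4$ of $xv$. Hence
\[
  \|\varphi\|_2^2\le\|\varphi\|_1=\|u\|_1\ll\rho^{N-1},\qquad
  \|u\|_2^2\gg\rho^{2\kappa+N-1}.
\]
By the spectral theorem, $s\mapsto\log\|e^{-s\Delta}\varphi\|_2^2$ is
convex. Its derivative at $t$ is $-2\cE(u)/\|u\|_2^2$. For small
$\rho$, it follows that
\[
  2t\,\frac{\cE(u)}{\|u\|_2^2}
  \le\log\frac{\|\varphi\|_2^2}{\|u\|_2^2}
  \le2\kappa\log\frac1\rho+O(1)\le\log\frac1\rho\le C_1\varepsilon t .
\]

Let $b:=\|u\|_2^2/(4\|u\|_1)$, so that $\rho^{2\kappa}\ll b\le1/4$.
From $(u-b)_+^2\ge u^2-2bu$ we get
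$\|(u-b)_+\|_2^2\ge\|u\|_2^2/2$. Also $\cE((u-b)_+)\le\cE(u)$, because
$s\mapsto(s-b)_+$ is a contraction. The normalization $w$ of $(u-b)_+$
thus satisfies (i).

Take a maximal $b\ell\rho$-separated subset of $\{u>b\}$. The open
balls of radius $b\ell\rho/2$ about its points are disjoint, and
$u\ge b/2$ on each of them. Its cardinality is therefore
$\ll\|u\|_1/(b\,(b\rho)^{N-1})\ll b^{-N}$. This proves (ii).
\end{proof}

\subsubsection{From the sphere to a simple factor}

A point of $S(V)$ may have a large stabilizer, so the pull-back of $w$
to $G$ need not have small support in the sense we require. We
therefore replace points by frames. The set of well-conditioned frames
is invariant, so restricting to it costs no energy. The next
proposition solves Problem \ref{problem}.

\begin{proposition}\label{prop.small}
Let $\eta,r_0\in(0,1]$. There is $C=C(G,\eta,r_0)$ with the following
property. If $\gamma(\mu)<\varepsilon<\sigma(\mu)/C$, then there are
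an index $i$, a radius $r\in(0,r_0)$, and a unit vector
$f\in L^2(G_i)$ such that $\cE(f)\le C\varepsilon$ and $f$ vanishes
outside a union of at most $r^{-\eta}$ balls of radius $r$.
\end{proposition}

\begin{proof}
Let $\kappa:=\eta/(4\max_{V\in\cV}(\dim V)^2)$. Let $\rho_0$ be small
in terms of $G$, $\eta$ and $r_0$, and take $C_1$ and $\lambda_0$ from
Lemma \ref{lem.conc}. There is $\lambda\ne0$ with
$\gamma(\mu;\pi_\lambda)<\varepsilon$. Only finitely many highest
weights have norm less than $\lambda_0$, so Lemma \ref{lem.low} forces
$|\lambda|\ge\lambda_0$ if $C$ is large. Lemmas \ref{lem.conc} and
\ref{lem.sphere} now provide $\rho<\rho_0$, $V$, $N$ and $w$.

\smallskip
$\bullet$ {\em Well-conditioned frames carry a fixed share of the
mass.} Consider the symmetric operator of trace one
\[
  \Sigma:=\int_{S(V)}yy^{\mathsf T}\,w(y)^2\,dy .
\]
For $g\in G$,
\[
  \|g\Sigma g^{-1}-\Sigma\|_{\HS}\le\|(gw)^2-w^2\|_1\le2\|gw-w\|_2,
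\]
so $\cE(\Sigma)\le4C_1\varepsilon$. Since $V$ is irreducible, no
non-zero symmetric operator of trace zero is invariant. Lemma
\ref{lem.low} then gives
\[
  \|\Sigma-N^{-1}\mathrm{Id}\|_{\HS}^2
  \ll C_1\varepsilon/\sigma(\mu)\le C_1/C .
\]
For large $C$ we thus have $\Sigma\ge(2N)^{-1}\mathrm{Id}$.

For $Y=(y_1,\dots,y_N)\in S(V)^N$, put $W(Y):=w(y_1)\cdots w(y_N)$.
Expanding the determinant, we find
\[
  \int(\det Y)^2\,W(Y)^2\,dY=N!\,\det\Sigma\ge2\beta,
  \qquad\text{where }\beta:=\tfrac12N!\,(2N)^{-N}.
\]
Since $|\det Y|\le1$, the $G$-invariant set
$\Omega:=\{Y\mid(\det Y)^2\ge\beta\}$ satisfies
$\int_\Omega W^2\ge\beta$.

\smallskip
$\bullet$ {\em Restriction to one orbit.} We have
$1-\langle gW,W\rangle=1-\langle gw,w\rangle^N\le
N(1-\langle gw,w\rangle)$, and so $\cE(W)\le NC_1\varepsilon$. For
$Y\in\Omega$, define $f_Y(g):=W(gY)$ for $g\in G$. The invariance of
$\Omega$ and Fubini's theorem give
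\[
  \int_\Omega\|f_Y\|_2^2\,dY=\int_\Omega W^2\ge\beta,\qquad
  \int_\Omega\cE(f_Y)\,dY\le\cE(W).
\]
We can therefore fix $Y\in\Omega$ with $f_Y\ne0$ and
$\cE(f_Y)\le\beta^{-1}NC_1\varepsilon\,\|f_Y\|_2^2$.

\smallskip
$\bullet$ {\em Projection to a factor.} The kernel of the action of
$G$ on $V$ is a product of some of the factors, and it omits at least
one factor $G_i$. By Lemma \ref{lem.sphere}(ii), the set $\{W>0\}$ is
covered by $O(\rho^{-2\kappa N^2})=O(\rho^{-\eta/2})$ products of
balls of radius $O(\rho)$. Suppose that $gY$ and $g'Y$ lie in the same
product. The matrix $Y$ has unit columns and $(\det Y)^2\ge\beta$, so
its inverse has norm $O(1)$. The operators defined by $g$ and $g'$ on
$V$ thus differ by $O(\rho)$. The quotient of $G$ by the kernel embeds
smoothly in $\End(V)$ and maps onto $G_i$. Hence the images of $g$ and
$g'$ in $G_i$ are at distance $O(\rho)$.

Write $G=G_i\times G'$, and for $z\in G_i$ let
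\[
  f(z):=\|f_Y(z,\cdot)\|_{L^2(G')}\,/\,\|f_Y\|_2 .
\]
Then $\|f\|_2=1$, and the triangle inequality in $L^2(G')$ gives
$\cE(f)\le\beta^{-1}NC_1\varepsilon$. The function $f$ vanishes
outside $O(\rho^{-\eta/2})$ balls whose radius $r$ is a fixed multiple
of $\rho$. If $\rho_0$ is small enough, then $r<r_0$ and the number of
balls is at most $r^{-\eta}$.
\end{proof}

\subsection{Products of simple groups}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Clearly $\gamma(\mu)\le\gamma(\mu_i)$. For $i\ne j$, the
representation $\Hom(\fg_i,\fg_j)$ has no non-zero invariant vector.
An isomorphism $\theta:\fg_i\to\fg_j$ is an isometry, so
$\|\theta\|_{\HS}\ge1$ and $\gamma(\mu)\le\sigma_{ij}(\mu)$. This
proves the upper bound.

Only finitely many compact adjoint simple groups have a given
dimension. By Proposition \ref{prop.pairs}, it is thus enough to prove
that $\gamma(\mu)\gg m(\mu)$ when $G$ is a product of at most two of
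them. Choose $r_0$ so that, for $r<r_0$, any union of at most $r^{-1}$
balls of radius $r$ in a factor $G_i$ has measure at most $1/2$. This
is possible since $\dim G_i\ge3$. Let $C$ be the constant of
Proposition \ref{prop.small} for $\eta=1$ and this $r_0$.

If $\gamma(\mu)\ge\sigma(\mu)/C$, we conclude by Lemma
\ref{lem.goursat}. Otherwise, take any $\varepsilon$ strictly between
these two numbers, and let $i$ and $f$ be given by Proposition
\ref{prop.small}. The Cauchy--Schwarz inequality gives
$|\int f|^2\le1/2$. Therefore
\[
  \tfrac12m(\mu)\le\gamma(\mu_i)\,\Big\|f-\int f\Big\|_2^2
  \le\cE(f)\le C\varepsilon .
\]
Now let $\varepsilon$ decrease to $\gamma(\mu)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.DF}]
Let $\nu$ be the image under $\tau$ of the uniform measure on $\cA$,
and let $\mu:=\check\nu*\nu$. Then $T_\mu=T_\nu^*T_\nu$, so
$\gamma(\mu)=1-(1-\kappa_\tau)^2$ lies between $\kappa_\tau$ and
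$2\kappa_\tau$. In the same way, $\gamma(\mu_i)\ge\kappa_{\tau_i}$.
Moreover, $\sigma_{ij}(\mu)=s_{ij}$ and
$\kappa_\tau\le\kappa_{\tau_i}$. Both bounds now follow from Theorem
\ref{thm.main}.
\end{proof}

\subsection{Thick sets of representations}

\begin{proof}[Proof of Theorem \ref{thm.thick}]
We begin by fixing the constants. By \eqref{eq.weyl}, there is an
integer $j_0$ such that, with
$j(\lambda):=\lfloor\log_2|\lambda|\rfloor+j_0$, we have
$\operatorname{Re}\chi_\lambda\ge d_\lambda/2$ on $B(2^{-j(\lambda)})$.
By Lemma \ref{lem.char}, there is $C_2$ such that
$|\chi_\lambda(g)|\le C_2\,2^{-a(j(\lambda)-k)}d_\lambda$ whenever
$d(g,1)>2^{-k-1}$. Choose $s\in(0,a)$ so small that
\[
  C_2\sum_{l\ge1}2^{-al}(2^{sl}-1)\le\tfrac14 .
\]
Since $\Lambda$ is thick, there is $\zeta>0$ such that, for all large
$J$, at least $\zeta J$ integers in $[1,J]$ have the form $j(\lambda)$
with $\lambda\in\Lambda$. Fix $0<\eta<\min\{1,s\zeta/3\}$, let $r_0$
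be small in terms of these data, and take $C$ from Proposition
\ref{prop.small}.

We may assume that $\gamma(\mu)<\sigma(\mu)/C$. For $\varepsilon$
strictly between these numbers, let $f$ and $r$ be given by that
proposition, and put $t:=\eta\log(1/r)/(C\varepsilon)$. Jensen's
inequality gives
$\|e^{-t\Delta/2}f\|_2^2\ge e^{-t\cE(f)}\ge r^\eta$. Write $f$ as a
sum of at most $r^{-\eta}$ functions $f_k$, carried by disjoint sets,
each contained in a ball of radius $r$. Then
$\langle gf_k,f_k\rangle=0$ for $g\notin B(2r)$, so
$\|e^{-t\Delta/2}f_k\|_2^2\le h_t(B(2r))\|f_k\|_2^2$. The triangle and
Cauchy--Schwarz inequalities yield
\[
  h_t(B(2r))\ge r^{2\eta}.
\]

Let $p_j:=h_t(B(2^{-j}))$ and $J:=\lfloor\log_2(1/(2r))\rfloor$. Then
$p_0=1$ and $p_J\ge r^{2\eta}\ge2^{-3\eta J}$. Call $j\in[1,J]$
{\em irregular} if $p_k>2^{s(j-k)}p_j$ for some $0\le k<j$. Start with
the largest irregular $j$, remove such an interval $(k,j]$, and repeat
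with the largest irregular index that is at most $k$. This covers the
irregular indices by disjoint intervals of total length at most
\[
  s^{-1}\log_2(p_0/p_J)\le3\eta J/s<\zeta J .
\]
Hence there is $\lambda\in\Lambda$ such that $j:=j(\lambda)$ lies in
$[1,J]$ and is not irregular. For this $\lambda$,
\begin{align*}
  e^{-t\gamma(\mu;\pi_\lambda)}
  \ge\frac1{d_\lambda}\int_G\operatorname{Re}\chi_\lambda\,dh_t
  &\ge\frac{p_j}2-C_2\sum_{k=0}^{j-1}2^{-a(j-k)}(p_k-p_j)\\
  &\ge\frac{p_j}4\ \ge\ \frac{r^{2\eta}}4\ \ge\ r^{3\eta}.
\end{align*}
Thus $\gamma(\mu;\pi_\lambda)\le3C\varepsilon$. Letting $\varepsilon$
decrease to $\gamma(\mu)$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.fredholm}]
(i) If $\gamma(\mu)>0$, then $1-T_\mu$ is invertible on $L^2_0(G)$. It
commutes with right translations, so it is Fredholm on
$L^2(G)_\alpha$.

For the converse, let $\Lambda_\alpha$ be the set of highest weights
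of the left $G$-module $L^2(G)_\alpha$. By Frobenius reciprocity, it
contains some $\lambda'$. Since $H\ne G$, the module $L^2(G/H)$ has a
highest weight $\lambda''\ne0$. Let $f'$ and $f''$ be corresponding
highest weight vectors. They are real analytic functions on $G$, so
$f'(f'')^k$ is not zero. It lies in $L^2(G)_\alpha$ and is a highest
weight vector of weight $\lambda'+k\lambda''$. Therefore every
cofinite subset of $\Lambda_\alpha\smallsetminus\{0\}$ is thick.

Suppose that $\gamma(\mu)=0$. Lemma \ref{lem.fixed} gives
$\sigma(\mu)>0$. Theorem \ref{thm.thick} then provides unit vectors
$v_k\in L^2(G)_\alpha$, lying in pairwise inequivalent irreducible
submodules, with $\cE(v_k)\to0$. They are orthonormal, and
$\|(1-T_\mu)v_k\|_2^2\le2\cE(v_k)$. So $1-T_\mu$ is not Fredholm on
$L^2(G)_\alpha$.

(ii) A gap on $\SO(k)$ gives one on the sphere. Conversely, the spaces
of spherical harmonics of positive even degree form a thick set of
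representations of the adjoint group of $\SO(k)$, which is simple. A
gap on the sphere thus gives a gap on the adjoint group, by Theorem
\ref{thm.thick} and Lemma \ref{lem.fixed}. Theorem \ref{thm.main},
with $n=1$, lifts it to $\SO(k)$.
\end{proof}

\end{document}
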